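\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{dummy}{anything}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{proposition}[dummy]{Proposition}
\newtheorem{corollary}[dummy]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{remark}[dummy]{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cy}[1]{\bZ/{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Top}{\mathrm{Top}}
\DeclareMathOperator{\Sign}{Sign}

\begin{document}

\title{Fixed sets of odd periodic homeomorphisms are integral cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

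\begin{abstract}
We show that, for any homeomorphism of odd prime period $p$ of an oriented manifold, the mod $p$ fundamental class of the fixed set lifts to an integral class. No local linearity or tameness is assumed. On a sphere, it follows that a fixed set of codimension $2d$ is cut out by $d$ eigenfunctions, as for a linear map. We deduce that every homeomorphism of $\bR^5$ or $\bR^6$ of period $p^aq^b$ has a fixed point. This removes the differentiability hypothesis from a theorem of P.~A.~Smith from 1960.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper, $G=\la g\ra$ is a cyclic group of odd prime order $p$, and $\zeta=e^{2\pi i/p}$. Manifolds are topological and second countable, and groups act by arbitrary homeomorphisms. By the classical theorem of P.~A.~Smith, if $G$ acts on an oriented manifold, then each component $F$ of the fixed set is an orientable mod $p$ cohomology manifold. If $r$ is its mod $p$ dimension, $F$ therefore has a fundamental class generating the Borel--Moore homology group $H_r^{BM}(F;\cy p)\cong\cy p$. In general $F$ is not a manifold, and Smith's method gives no information about it at the primes different from $p$.

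A basic problem is to find out what a \emph{manifold} imposes on the singular set of an action, beyond the conclusions of Smith theory. Kulkarni's question \cite{kulkarni} about pseudofree dihedral actions on spheres is one instance. Edmonds \cite{edmonds} and Hambleton \cite{hambleton} answered it for locally linear actions. In half of the even dimensions there is no homological obstruction, and Hambleton's proof uses local linearity to reach a surgery obstruction. Here we obtain a restriction of the same origin which holds for all actions.

\begin{thma}
Let $G$ act on an oriented manifold, and let $F$ be a component of the fixed set, of mod $p$ dimension $r$. Then the fundamental class of $F$ is the reduction of a class in $H_r^{BM}(F;\bZ)$. Equivalently, the reduction map
$$H^r_c(F;\bZ)\to H^r_c(F;\cy p)\cong\cy p$$
lifts to a homomorphism $H^r_c(F;\bZ)\to\bZ$.
\end{thma}

For example, mod $p$ cohomology cannot distinguish $H_c^r(F;\bZ)=\bZ$ from $H_c^r(F;\bZ)=\bZ[1/q]$, for a prime $q\neq p$. Theorem A says that the second case never occurs. For actions on spheres the theorem takes a geometric form.

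\begin{thmb}
Let $G$ act non-trivially on $M=S^n$ or $\bR^n$, with fixed set $F$ of mod $p$ dimension $n-2d$. Then there is a continuous map $\phi\colon M\to\bC^d$ such that $\phi(gx)=\zeta\phi(x)$ and $\phi^{-1}(0)=F$.
\end{thmb}

The empty set has dimension $-1$ here. The number $d$ is the least possible.

Smith asked whether every periodic homeomorphism of $\bR^n$ has a fixed point, or equivalently whether a periodic homeomorphism of $S^n$ which fixes one point must fix another. This is true for prime power periods \cite{smith41}. For other periods there are counterexamples, found by Conner and Floyd \cite{cf} and Kister \cite{kister}, and brought down to $\bR^7$ by Haynes, Kwasik, Mast and Schultz \cite{hkms}. Smith \cite{smith60} showed that there are none for $n\leq4$, and no \emph{differentiable} ones of period $pq$ for $n=5,6$ (see also \cite[\S4]{survey}). Theorem B allows us to treat homeomorphisms in these two dimensions.

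\begin{thmc}
Let $P$ and $Q$ be groups of prime power order. Every action of $P\times Q$ on $\bR^n$, $n\leq6$, has a fixed point, and no action of $P\times Q$ on $S^n$, $n\leq 6$, has exactly one fixed point.
\end{thmc}

Together with \cite{hkms}, this settles Smith's question in every dimension for periods with two prime divisors: a fixed point is forced if and only if $n\leq6$.

\begin{remark}
The idea of the proof is that the local contribution of $F$ to the $G$-signature can still be defined for a wild action. It has bounded denominators, and its leading $p$-adic term is the fundamental class of $F$.

Several ingredients are borrowed. We use the signature of a non-compact manifold in codimension one, due to Novikov \cite{novikov}, with coefficients in flat bundles over products of surfaces, as in Gromov's proof \cite{gromov} of the topological invariance of the rational Pontryagin classes. We evaluate it on cohomotopy classes, following Thom \cite{thom}. The use of the denominator in the fixed point formula goes back to Atiyah and Bott \cite{ab}. Equivariant signature classes for certain non-smooth actions were constructed in \cite{csw} and \cite{rw}. The closest work in spirit is the recent preprint \cite{hs} on the Hilbert--Smith conjecture, which also rests on a bound for the denominators of signatures attached to a wild action. We use no results from these last three papers.
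\end{remark}

\section{The linking number}

We use Alexander--Spanier cohomology, which agrees with \v Cech cohomology, and with singular cohomology on manifolds. In this section the coefficients are $\cy p$. We need the following standard facts (see \cite[Chapters I, III, V]{borel} and \cite[V.16]{sheaf}).

\begin{enumerate}
\item[(S1)] For any prime $q$, the fixed set of a finite $q$-group acting on a manifold $M$ is locally connected, and its components are mod $q$ cohomology manifolds. If $q$ is odd and $M$ is oriented, they are orientable and have even codimension.
\item[(S2)] If $M=\bR^n$, this fixed set is non-empty and mod $q$ acyclic. It has the mod $q$ compactly supported cohomology of $\bR^r$, where $r$ is its mod $q$ dimension.
\item[(S3)] Let $F$ be a connected, orientable mod $p$ cohomology $r$-manifold. Then $H^r_c(F)\cong\cy p$, $H^i_c(F)=0$ for $i>r$, and $H^r_c(F')=0$ for every proper closed subset $F'$. For all sufficiently small open neighbourhoods $V$ of a point, $H^i_c(V)\to H^i_c(F)$ is zero for $i\neq r$. If $F$ is second countable and $r\leq2$, then $F$ is a manifold.
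\end{enumerate}

Let $G$ act on an oriented $n$-manifold $M$, with connected fixed set $F$ of mod $p$ dimension $r=n-2d\geq 0$, where $d\geq1$. Put $X=M/G$. Then $X^0=X-F$ is an oriented manifold, and its covering $M-F$ is classified by a map $X^0\to BG$. Using Poincar\'e duality we get a \emph{linking number}
$$\lambda\colon H^r_c(F)\xrightarrow{\ \delta\ }H^{r+1}_c(X^0)\cong H_{2d-1}(X^0)\to H_{2d-1}(BG)\cong\cy p .$$

\begin{lemma}\label{linking}
The map $\lambda$ is an isomorphism.
\end{lemma}

\begin{proof}
Write $H^*_{G,c}$ for Borel cohomology with compact supports, and let $t_j$ generate $H^j(BG)$. Let $U$ be a small connected invariant neighbourhood of a point $x\in F$. The group $H^*(U,U-x)$ is concentrated in degree $n$, so $H^n_G(U,U-x)\cong H^n(U,U-x)$. Hence the restriction $H^n_{G,c}(U)\to H^n_c(U)$ is onto. Restriction followed by transfer is multiplication by $p$, so the transfer $H^n_c(U)\to H^n_{G,c}(U)$ is zero.

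Let $\mu\in H^n_c((U-F)/G)=H^n_{G,c}(U-F)$ be dual to a point. It is a transfer, so it maps to zero in $H^n_{G,c}(U)$. By exactness,
$$\mu=\delta\Big(\sum_i u_i\otimes t_{n-1-i}\Big),\qquad u_i\in H^i_c(F\cap U).$$
Now extend by zero from $U$ to $M$. By (S3), only the term $i=r$ survives. Since $\delta$ is linear over $H^*(BG)$ up to sign, the class $\delta(u_r)\cup t_{2d-1}$ has value $\pm1$ on the fundamental class of $X^0$. Thus $\lambda(u_r)\neq0$.
\end{proof}

\section{The signature of a proper map}

In this section we fix $d\geq1$ and an odd integer $r=2k+1\geq 2d+2$. We put $n=r+2d$ and $m=k+d$, so that $n=2m+1$. A \emph{$G$-manifold} is an oriented manifold with an orientation-preserving $G$-action.

Let $V$ be a real representation of $G$, possibly of infinite dimension, with an invariant symmetric or skew-symmetric form of finite rank. The quotient of $V$ by the radical has a $g$-signature \cite[\S6]{as}, which we denote by $\Sign(g,V)\in\bZ[\zeta]$. It is unchanged if the form is pulled back along an equivariant surjection. For every invariant subspace $J$ we have
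\begin{equation}\label{perp}
\Sign(g,V)=\Sign(g,J)+\Sign(g,J^\perp).
\end{equation}
Indeed, we may assume $V$ non-singular. Then $I=J\cap J^\perp$ is isotropic, $V$ has the same $g$-signature as $I^\perp/I$, and $I^\perp/I=J/I\oplus J^\perp/I$.

\begin{definition}
A \emph{cut} of an $n$-dimensional $G$-manifold $Y$ is an invariant function $\chi\colon Y\to\{0,1\}$ whose set of discontinuities is compact.
\end{definition}

A cut is an Alexander--Spanier $0$-cochain, and it defines an invariant class $\tau=[\delta\chi]\in H^1_c(Y;\bR)$. Two cuts which agree off a compact set define the same class. Let $\cL$ be an equivariant flat real vector bundle over $Y$, with an invariant flat non-singular pairing, symmetric or skew-symmetric. We obtain an invariant form
$$(x,y)\mapsto\la\tau\cup x\cup y,[Y]\ra\qquad\text{on }H^m(Y;\cL).$$
It has finite rank, because the Poincar\'e dual of $\tau$ is carried by a finite complex. We write $s(Y,\chi,\cL)$ for its $g$-signature.

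\begin{lemma}\label{restriction}
Let $A\subset Y$ be an invariant open set, and suppose that $\chi$ is constant on a neighbourhood of $Y-A$. Then $s(A,\chi,\cL)=s(Y,\chi,\cL)$.
\end{lemma}

\begin{proof}
Replacing $\chi$ by $1-\chi$ changes the sign of both sides, so we may assume that $\chi=1$ near $Y-A$. The restriction $H^m(Y;\cL)\to H^m(A;\cL)$ preserves the forms. Let $J$ be its image. By \eqref{perp}, it suffices to show that the form vanishes on $J^\perp$. We will write each element of $J^\perp$ as the sum of an element of $J$ and an element of the radical.

Let $x$ be a cocycle on $A$ representing an element of $J^\perp$. The cocycle $\delta\chi\cup x$ has compact support in $A$, and its extension by zero pairs trivially with $H^m(Y;\cL)$. By Poincar\'e duality, $\delta\chi\cup x=\delta y$ for a cochain $y$ with compact support in $Y$. The cochain $(1-\chi)x$ extends by zero over $Y$, and
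$$x_1=(1-\chi)x+y$$
is a cocycle on $Y$. On $A$, put $x_2=x-x_1=\chi x-y$. Then $(1-\chi)x_2=-(1-\chi)y$ has compact support in $A$, and its coboundary is $-\delta\chi\cup x_2$. So $\tau\cup[x_2]=0$ in $H^{m+1}_c(A;\cL)$, and $[x_2]$ lies in the radical.
\end{proof}

Let $\Sigma$ be a hyperbolic surface of genus $2$. A lift of its holonomy to $SL_2(\bR)$ gives a flat symplectic plane bundle $\cE_0$. The cohomology $H^*(\Sigma;\cE_0)$ is $4$-dimensional and concentrated in degree $1$, and its symmetric cup product form has signature $\pm4$ (see \cite{meyer}, \cite{gromov}). Let $B=\Sigma^k$, and let $\cE$ be the external tensor product of $k$ copies of $\cE_0$. Then $H^*(B;\cE)$ is concentrated in degree $k$, with a definite form of rank $4^k$. If $Z$ is a compact $2d$-dimensional $G$-manifold with boundary, the K\"unneth formula gives
\begin{equation}\label{kunneth}
\Sign\big(g,H^m(Z\times B,\partial Z\times B;\cE)\big)=\pm4^k\Sign(g,Z).
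\end{equation}
Here and below, signs denoted $\pm$ depend only on the dimensions.

Since $\Sigma\times\bR$ embeds in $\bR^3$, induction on $k$ gives an open embedding $B\times\bR\subset\bR^r$. We fix one, and take $\infty$ as the base point of $S^r=\bR^r\cup\infty$.

For a locally compact separable metric space $X$ of dimension at most $n$, let $\pi^r_c(X)$ be the set of homotopy classes of based maps $X^+\to S^r$. Since $n\leq2r-2$, this is an abelian group, equal to the stable \v Cech cohomotopy group of $X^+$. For a closed subset $X'$, the sequence
$$\pi^r_c(X-X')\to\pi^r_c(X)\to\pi^r_c(X')$$
is exact \cite{spanier}. This applies to the orbit space of an $n$-dimensional $G$-manifold $W$, which is the union of the closed fixed set and an open $n$-manifold.

Let $f\colon(W/G)^+\to S^r$ be a based map, regarded also as an invariant map on $W$. Over $B\times\bR$ write $f=(f_1,f_2)$, and let $\chi_f$ be the characteristic function of $\{f_2>0\}$. This is a cut, since $f^{-1}(B\times0)$ is compact. We define
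$$s_W(f)=s\big(f^{-1}(B\times\bR),\,\chi_f,\,f_1^*\cE\big)\in\bZ[\zeta].$$

\begin{proposition}\label{signature}
This defines a homomorphism $s_W\colon\pi^r_c(W/G)\to\bZ[\zeta]$. It commutes with extension by zero from invariant open subsets of $W$, and it vanishes if the action on $W$ is free.
\end{proposition}

\begin{proof}
By two applications of Lemma \ref{restriction}, $s_W(f)$ can be computed on $f^{-1}(B\times(-a,a))$, for any $a>0$. Put $Y=f^{-1}(B\times(-2,2))$, and let $f'$ be a based map uniformly close to $f$. Then $f'(Y)\subset B\times\bR$, and $Y$ contains $Y'=f'^{-1}(B\times(-1,1))$. On $Y$ we have $|f_2-f_2'|<1/2$, so $\chi_f$ and $\chi_{f'}$ agree off a compact set. The maps $f_1,f_1'\colon Y\to B$ are homotopic through invariant maps, along short geodesics, so the two flat bundles are equivariantly isometric. Hence
$$s_W(f)=s(Y,\chi_{f'},f_1'^*\cE)=s(Y',\chi_{f'},f_1'^*\cE)=s_W(f'),$$
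where the middle equality is Lemma \ref{restriction} for $Y\supset Y\cap\{f_2'<1\}\supset Y'$. Since $(W/G)^+$ is compact, it follows that $s_W$ is constant along homotopies.

To add two classes, one deforms $(f,f')$ into $S^r\vee S^r$ and composes with the folding map. The inverse image of $\bR^r$ is then a disjoint union, so $s_W$ is additive. Extension by zero does not change the inverse image of $\bR^r$.

If the action is free, then $W/G$ is a manifold. By topological transversality (\cite[Essay III]{ks}, \cite[\S9.5]{fq}), we may assume that over $\bR^r$ the map $f$ is a projection $Z\times\bR^r\to\bR^r$, where $Z$ is a closed free $G$-manifold. Such a manifold has $\Sign(g,Z)=0$ \cite[\S14B]{wall}, and \eqref{kunneth} gives $s_W(f)=0$.
\end{proof}

\section{The $\rho$-invariant}

Let $N$ be a closed free $G$-manifold of dimension $2d-1$. The oriented bordism group $\Omega^{\Top}_{2d-1}(BG)$ is finite, since $\Omega_*^{\Top}$ is finitely generated in each degree and finite in odd degrees \cite{ks}. We denote its order by $e$. The disjoint union $eN$ of $e$ copies of $N$ bounds a compact free $G$-manifold $Z$, and
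$$\rho(N)=\Sign(g,Z)/e\in\bQ(\zeta)$$
is the usual $\rho$-invariant \cite[\S14B]{wall}. It can be computed from any free null-bordism of any multiple of $N$, and modulo $\bZ[\zeta]$ it is an additive bordism invariant.

Let $\deg N\in H_{2d-1}(BG;\bZ)\cong\cy p$ be the image of $[N/G]$. We normalize it so that the sphere $S^{2d-1}\subset\bC^d$, with $g$ acting by $\zeta$, has degree $1$. The ring $\cO=\bZ_{(p)}[\zeta]$ is a discrete valuation ring, with uniformizer $\varpi=1-\zeta$ and residue field $\cy p$. The next congruence is familiar for smooth manifolds. We need it in the topological category.

\begin{lemma}\label{rho}
We have $\varpi^d\rho(N)\in\cO$, and $\varpi^d\rho(N)\equiv\pm2^d\deg N\pmod\varpi$.
\end{lemma}

\begin{proof}
The Atiyah--Bott formula \cite{ab} gives
$$\rho(S^{2d-1})=\pm\Big(\frac{1+\zeta}{1-\zeta}\Big)^d,$$
so the lemma holds for the sphere. After subtracting copies of the sphere we may assume that $\deg N=0$, and we must show that $\varpi^{d-1}\rho(N)\in\cO$. Give $BG$ its usual structure with one cell in each dimension. By the Atiyah--Hirzebruch spectral sequence, the bordism class of $N/G$ comes from the $(2d-2)$-skeleton.

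Let $C$ be the closed Riemann surface $y^2=x^p-1$, with $g(x,y)=(\zeta x,y)$. Its holomorphic differentials have the basis $x^{j-1}dx/y$, for $1\leq j\leq(p-1)/2$. Therefore
$$\Sign(g,C)=\pm\sum_{j=1}^{(p-1)/2}(\zeta^j-\zeta^{-j})\equiv\mp\frac{p^2-1}{4}\,\varpi\pmod{\varpi^2},$$
and so $\Sign(g,C)$ is a uniformizer of $\cO$.

Over a finite skeleton $K$ of $BG$, the smooth bundle $EG\times_GC\to BG$ defines a cobordism class $\theta\in MSO^{-2}(K)$. Cap product with $\theta$ on $\Omega_*^{\Top}(K)$ is the operation $N\mapsto N\times C$ on free $G$-manifolds. The class $\theta$ vanishes on the $1$-skeleton, because $MSO^{-2}(S^1)=\Omega_2^{SO}\oplus\Omega_3^{SO}=0$. So this operation lowers the skeleton filtration by $2$. It follows that $N\times C^{d-1}$ is freely bordant to a manifold of the form $G\times N_0$, which has $\rho$-invariant zero. Hence
$$\rho(N)\Sign(g,C)^{d-1}=\pm\rho(N\times C^{d-1})\in\bZ[\zeta],$$
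as required.
\end{proof}

\section{The fixed set}

In this section $M$ is an $n$-dimensional $G$-manifold with connected fixed set $F$ of mod $p$ dimension $r=n-2d$. We assume that $d\geq1$ and that $r=2k+1\geq2d+2$, and we put $X=M/G$ and $X^0=X-F$ as before.

We want to apply the signature to a class $u\in\pi^r_c(F)$. In general $u$ does not extend over $X$, and we remove the obstruction by surgery on the free part.

\begin{definition}
A \emph{cap} is a pair $(T,Z)$. The \emph{tube} $T=N\times D^{r+1}\subset M-F$ is an invariant submanifold with bicollared boundary, where $N$ is a closed free $G$-manifold of dimension $2d-1$ and $G$ acts trivially on the disc. The manifold $Z$ is a compact free $G$-manifold with $\partial Z=eN$.
\end{definition}

Let $\cC$ be a finite set of caps with disjoint tubes. We form a $G$-manifold $W_\cC$ from $eM$ by replacing $eN\times D^{r+1}$ with $Z\times S^r$, for each cap in $\cC$. Its fixed set is $eF$. We say that $\cC$ \emph{caps} $u$ if the class $(u,\dots,u)\in\pi^r_c(eF)$ is the restriction of some $\tilde u\in\pi^r_c(W_\cC/G)$. In that case we set
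$$\ell_\cC(u)=s_{W_\cC}(\tilde u)/e .$$
Two choices of $\tilde u$ differ by a class extended by zero from the free part. So $\ell_\cC(u)$ is well defined, by Proposition \ref{signature}.

We write $\bar u\in H^r_c(F;\cy p)$ for the mod $p$ Hurewicz image of $u$.

\begin{lemma}\label{cap}
Let $u\in\pi^r_c(F)$, and let $K\subset X^0$ be compact. Then $u$ is capped by a single cap $(N\times D^{r+1},Z)$, whose tube lies over $X^0-K$. For this cap,
$$\deg N=\pm\lambda(\bar u)\qquad\text{and}\qquad\ell_\cC(u)\equiv\pm4^k\rho(N)\pmod{\bZ[\zeta]}.$$
\end{lemma}

\begin{proof}
Represent $u$ by a map $F^+\to S^r$. By the Tietze theorem, it extends to a map $\Phi\colon X^+\to D^{r+1}$ sending $K$ to the base point of $S^r$. The inverse image of the open disc is an open subset of the manifold $X^0-K$, and $\Phi$ is proper over the open disc. After a change on a compact set, we may assume that $\Phi$ is transverse to $0$. Then $\Phi$ is a product projection over a small disc around $0$. The inverse image in $M$ of a smaller disc is our tube $T=N\times D^{r+1}$. The class $[N/G]$ is Poincar\'e dual, up to sign, to the coboundary of the Hurewicz image of $u$. This proves the formula for $\deg N$.

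Choose any $Z$ with $\partial Z=eN$, and let $\cC=\{(T,Z)\}$. Define $f\colon(W_\cC/G)^+\to S^r$ to be $\Phi/|\Phi|$ on each copy of $M-\operatorname{int}T$, and the projection on $Z\times S^r$. This map extends $(u,\dots,u)$, so $\cC$ caps $u$.

We have a decomposition
$$Y=f^{-1}(B\times\bR)=eA\,\cup\,(Z\times B\times\bR),$$
where $A\subset M-\operatorname{int}T$ is a $G$-manifold with boundary $N\times B\times\bR$. Let $V=H^m(Y)$, with coefficients in $f_1^*\cE$ understood. Let $J\subset V$ be the image of
$$H^m(Y,eA)\cong H^m(Z\times B,\partial Z\times B).$$
By \eqref{kunneth}, $\Sign(g,J)=\pm4^ke\rho(N)$. By Poincar\'e--Lefschetz duality for the compact manifold $Z\times B$, a class in $V$ is orthogonal to $J$ exactly when it restricts to zero on $Z\times B\times\bR$. So $J^\perp$ is the image of
$$H^m(Y,Z\times B\times\bR)\cong H^m(A,\partial A)^{\oplus e}.$$
The form on this space is the orthogonal sum of $e$ copies of a single form of finite rank. Hence $\Sign(g,J^\perp)\in e\,\bZ[\zeta]$. The congruence now follows from \eqref{perp}, on dividing by $e$.
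\end{proof}

\begin{lemma}\label{additive}
The number $\ell(u)=\ell_\cC(u)$ does not depend on $\cC$, and
$$\ell\colon\pi^r_c(F)\to e^{-1}\bZ[\zeta]$$
is a homomorphism.
\end{lemma}

\begin{proof}
Suppose first that $\cC$ caps $u$, and that $\cC\subset\cC'$. Let $U\subset W_\cC$ be the complement of all the copies of the additional tubes. The quotient of a tube is homotopy equivalent to a closed manifold of dimension $2d-1<r$, so its group $\pi^r_c$ vanishes. Hence $\tilde u$ is extended by zero from $U/G$. But $U$ is also an open subset of $W_{\cC'}$. So $\cC'$ caps $u$, and $\ell_{\cC'}(u)=\ell_\cC(u)$ by Proposition \ref{signature}.

Now let $\cC_1$ and $\cC_2$ both cap $u$. By Lemma \ref{cap}, $u$ is capped by some $\cC_3$ whose tube is disjoint from all the tubes of $\cC_1$ and $\cC_2$. Comparison with $\cC_1\cup\cC_3$ and $\cC_2\cup\cC_3$ gives $\ell_{\cC_1}(u)=\ell_{\cC_3}(u)=\ell_{\cC_2}(u)$. In the same way, any two classes are capped by a common $\cC$, and additivity follows from that of $s_{W_\cC}$.
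\end{proof}

\begin{proof}[The proof of Theorem A]
For $R=\bZ$ or $\cy p$ there is a universal coefficient sequence, natural in $R$ (see \cite{milnor}):
$$0\to\operatorname{Ext}(H^{r+1}_c(F;\bZ),R)\to H_r^{BM}(F;R)\to\operatorname{Hom}(H^r_c(F;\bZ),R)\to0 .$$
Reduction mod $p$ is onto on the Ext terms. So the two forms of the theorem are equivalent, and we prove the second.

If $F$ has codimension zero, then it is a component of the manifold $M$, by (S3), and there is nothing to prove. Otherwise we delete the other components of the fixed set, whose union is closed by (S1). Multiplying $M$ by $\bR^j$, with the trivial action, only shifts the groups $H^*_c(F)$. So we may adopt the assumptions of this section.

By Lemmas \ref{rho}, \ref{cap} and \ref{additive}, the map $\varpi^d\ell$ is a homomorphism from $\pi^r_c(F)$ to
$$\Lambda=e^{-1}\bZ[\zeta]\cap\cO,$$
and it satisfies
$$\varpi^d\ell(u)\equiv\pm2^{2k+d}\lambda(\bar u)\pmod\varpi .$$
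Since $p$ is odd and $\lambda$ is an isomorphism (Lemma \ref{linking}), the map $u\mapsto\bar u\in\cy p$ factors through $\Lambda$. But $\Lambda$ is a finitely generated free abelian group. So $u\mapsto\bar u$ lifts to a homomorphism $\psi\colon\pi^r_c(F)\to\bZ$.

It remains to pass to cohomology. Let $h\colon\pi^r_c(F)\to H^r_c(F;\bZ)$ be the Hurewicz map. By the Atiyah--Hirzebruch spectral sequence, its kernel and cokernel have finite filtrations by subquotients of the groups $H^j_c(F;\pi_i^s)$, with $r<j\leq n$ and $i\geq1$. The stable stems $\pi_i^s$ are finite, and $H^j_c(F;\cy p)=0$ for $j>r$. So the kernel and cokernel of $h$ are annihilated by an integer $b$ prime to $p$, and we may take $b\equiv1\pmod p$. Given $v\in H^r_c(F;\bZ)$, choose $u$ with $h(u)=bv$. The integer $\psi(u)$ does not depend on this choice, since $\ker h$ is torsion. The map $v\mapsto\psi(u)$ is the required lift.
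\end{proof}

One consequence is that the fixed set is visible at all primes.

\begin{corollary}
In the situation of Theorem A, suppose that the covering dimension of $F$ is also $r$. Then $H^r_c(F;\bZ)$ has an infinite cyclic direct summand, and $F$ has cohomological dimension $r$ with respect to every non-zero coefficient group.
\end{corollary}

\begin{proof}
Since $H^{r+1}_c(F;\bZ)=0$, we have $H^r_c(F;R)=H^r_c(F;\bZ)\otimes R$ for every abelian group $R$. In particular the reduction map is onto, so its lift to $\bZ$ is non-zero.
\end{proof}

\section{Spheres and Euclidean spaces}

\begin{proof}[The proof of Theorem B]
It is enough to construct an equivariant map $M-F\to S^{2d-1}$. We then obtain $\phi$ by multiplying by a non-negative invariant function with zero set $F$. If $F$ is empty, then $n=2d-1$ and the map exists for dimensional reasons. Otherwise, by deleting a fixed point from $S^n$ if necessary, we may assume that $M=\bR^n$.

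Put $r=n-2d$, $X=M/G$ and $X^0=X-F$. By (S2) and Alexander duality, $M-F$ has the mod $p$ cohomology of $S^{2d-1}$. Since $X^0$ is finite dimensional, the Gysin sequence gives
\begin{equation}\label{lens}
H^j(X^0;\cy p)\cong
\begin{cases}
H^j(BG;\cy p),& j\leq2d-1,\\
0,& j\geq2d.
\end{cases}
\end{equation}
In particular, there is no equivariant map from $M-F$ to $S^{2d-3}$.

We claim that the integral coboundary
$$\delta\colon H^r_c(F;\bZ)\to H^{r+1}_c(X^0;\bZ)\cong H_{2d-1}(X^0;\bZ)$$
is an isomorphism. The mod $p$ coboundary is an isomorphism, by \eqref{lens} and Lemma \ref{linking}. Also $H^r_c(X^0;\cy p)=0$ and $H^{r+1}_c(F;\cy p)=0$. Hence $H^j_c(X;\cy p)=0$ for $j=r,r+1$, and the groups $H^j_c(X;\bZ)$ are $p$-divisible in these degrees. They are also annihilated by $p$, by the transfer, since $H^j_c(\bR^n;\bZ)=0$. So they vanish, and the claim follows.

Let $t\in H^{2d-1}(X^0;\cy p)$ be the image of a generator of $H^{2d-1}(BG;\cy p)$. By the claim and Theorem A, the homomorphism $H_{2d-1}(X^0;\bZ)\to\cy p$ defined by $t$ lifts to $\bZ$. By the universal coefficient theorem, $t$ is the reduction of an integral class, so its integral Bockstein is zero. The Bockstein maps $H^{2d-1}(BG;\cy p)$ onto $H^{2d}(BG;\bZ)$. Therefore the map
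$$H^{2d}(BG;\bZ)\to H^{2d}(X^0;\bZ)$$
is zero. The primary obstruction to an equivariant map $M-F\to S^{2d-1}$ is the Euler class of the representation $\bC^d$. It lies in the image of this map, and so it vanishes.

To deal with the higher obstructions, replace $X^0$ by a homotopy equivalent finite dimensional CW complex. Suppose that the map is defined over the $j$-skeleton, where $j\geq2d$. The next obstruction lies in $H^{j+1}(X^0;\pi_j(S^{2d-1}))$. The coefficients are constant and finite, and the $p$-primary part of this group is zero by \eqref{lens}. Choose $a\equiv1\pmod p$ divisible by all the other primes which divide the order of $\pi_j(S^{2d-1})$. Multiplying the argument of the first coordinate by $a$ gives an equivariant self-map $\omega$ of $S^{2d-1}$, of degree $a$. The telescope of $\omega$ is the localization of the sphere away from $a$, so some iterate of $\omega_*$ annihilates the part of $\pi_j(S^{2d-1})$ of order prime to $p$. After composing our map with this iterate, the obstruction vanishes. The construction ends after finitely many steps.
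\end{proof}

In codimension two we can now use a linking argument of the kind which is available for differentiable actions.

\begin{corollary}\label{meet}
Let $G$ act on $M=S^n$ or $\bR^n$, with fixed set $F$ of mod $p$ dimension $n-2$. Let $E\subset M$ be a non-empty closed invariant subset which is connected and locally connected. If $H^1(E;\cy q)=0$ for some prime $q$, then $E$ meets $F$.
\end{corollary}

\begin{proof}
If not, Theorem B gives an equivariant map $E\to S^1$. The group $[E,S^1]=H^1(E;\bZ)$ is $q$-divisible. So the induced homomorphism $\pi_1(E)\to\bZ$ is divisible by every power of $q$, and hence zero. A connected, locally connected, locally compact metric space is path connected and locally path connected. Therefore the map has the form $e^{2\pi i\theta}$, for a continuous function $\theta\colon E\to\bR$. The function $\theta(gx)-\theta(x)$ takes values in $1/p+\bZ$, so it is a non-zero constant. But its sum over an orbit is zero.
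\end{proof}

\begin{proof}[The proof of Theorem C]
The statement for $S^n$ follows from the statement for $\bR^n$, by deleting a fixed point. By (S2), we may assume that $P$ is a $p$-group and $Q$ is a $q$-group for distinct primes, with $p$ odd. We may also assume that $P$ is non-trivial and acts effectively.

Let $F$ be the fixed set of $P$ in $\bR^n$. By (S1)--(S3), it is an orientable, mod $p$ acyclic cohomology manifold, whose codimension $n-r$ is even and positive. If $r\leq2$, then $F$ is a manifold, and hence homeomorphic to $\bR^r$. In this case $Q$ has a fixed point in $F$, by (S2).

Since $n\leq6$, the only other possibility is $r=n-2$. Let $G\leq P$ have order $p$. Its fixed set contains $F$, and is a connected cohomology manifold of mod $p$ dimension at most $n-2$. By (S3) it is equal to $F$. The fixed set $E$ of $Q$ is $G$-invariant, and by (S1) and (S2) it is non-empty, locally connected and mod $q$ acyclic. By Corollary \ref{meet}, $E$ meets $F$. Any point of $E\cap F$ is fixed by $P\times Q$.
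\end{proof}

\begin{remark}
The method says nothing about the analogue of Theorem A for involutions, since the local term $(1+\zeta)/(1-\zeta)$ vanishes at $\zeta=-1$. We do not know whether Theorem A holds for $p=2$, or for the fixed sets of general groups of odd prime power order.
\end{remark}

\end{document}
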